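\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,geometry,hyperref}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Cyc}{\mathcal{Z}}
\newcommand{\Var}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{definition}{Definition}[section]

\begin{document}
\title[Generic density of minimal varieties]{Generic density of minimal varieties in every dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce a continuation argument which produces minimal varieties for open sets of metrics, without any perturbation theory for their singularities. Let $M^{n+1}$ be a closed manifold of any dimension $n+1\geq 3$. For a $C^\infty$-generic metric, we find closed embedded minimal hypersurfaces of finite Morse index, with singular sets of dimension at most $n-7$, which converge to $M$ in the Hausdorff distance. This removes the restriction $n+1\leq 7$ from the density theorem of Irie, Marques and Neves. The corresponding statement is proved for stationary integral varifolds of each dimension $1\leq k\leq n$. Both results also hold generically in each conformal class.
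\end{abstract}

\maketitle

\section*{Introduction}

This paper is about where minimal varieties lie in a generic closed Riemannian manifold, in the dimensions and codimensions in which they can be singular.

Throughout, $M$ is a closed connected manifold of dimension $n+1$. We denote by $\mathcal G$ either the space of all smooth metrics on $M$ or a single conformal class, with the $C^\infty$ topology. A property is generic if it holds on a countable intersection of open dense subsets of $\mathcal G$. There are two main results, one for hypersurfaces and one for arbitrary codimension. As in \cite{SongIndex}, a closed embedded minimal hypersurface is allowed a closed singular set of Hausdorff dimension at most $n-7$ (empty if $n\leq 6$), and its Morse index is that of its regular part.

\begin{theo}\label{maina}
Let $n\geq 2$ be arbitrary. For a generic $g\in\mathcal G$, there is a sequence of closed embedded minimal hypersurfaces $\Sigma_l\subset (M,g)$, each of finite Morse index, which converges to $M$ in the Hausdorff distance. In particular, the union of the connected closed embedded minimal hypersurfaces of $(M,g)$ is dense.
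\end{theo}

\begin{theo}\label{mainb}
Let $1\leq k\leq n$. For a generic $g\in \mathcal G$, there is a sequence of stationary integral $k$-varifolds in $(M,g)$ whose supports converge to $M$ in the Hausdorff distance. In particular, there are infinitely many stationary integral $k$-varifolds with connected and pairwise distinct supports, and the union of these supports is dense.
\end{theo}

By the monotonicity formula, the area of $\Sigma_l$ in each nonempty open set tends to infinity. The $\Sigma_l$ are connected when $\Ric_g>0$, by the Frankel property for singular hypersurfaces \cite{Zhou}; we do not claim this for other metrics. In higher codimension we prove no regularity beyond Allard's \cite{Allard}, which gives smoothness on an open dense part of the support.

Both theorems come from a closing lemma in which only \emph{countably many} perturbations of the metric are allowed. By a \emph{minimal $k$-variety} we mean a stationary integral $k$-varifold of finite index (see Subsection \ref{notation}). When $k=n\geq 2$, we also require its support to be a smooth embedded hypersurface outside a closed set of dimension at most $n-7$.

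\begin{theo}\label{closing}
Let $1\leq k\leq n$ and let $g$ be any metric on $M$. Let $B_1,\dots,B_N$ be disjoint closed balls, and let $\phi_j:M\to[0,1]$ be a nonzero smooth function supported in the interior of $B_j$. Then there is a point $t\in[0,1]^N$ with rational coordinates such that the metric
$$g_t=\Big(1+\sum_{j=1}^N t_j\phi_j\Big)^{2/k}g$$
has a minimal $k$-variety whose support meets every $B_j$.
\end{theo}

Our motivation is the program described by A. Song in \cite{SongIndex}, which asks how complicated min-max hypersurfaces are and how they are distributed. On the first question there are results in every dimension. Song bounds the Betti numbers when $n+1\leq 7$, and the size of the singular set when $n+1\geq 8$, in terms of area and index; see R. Caniato \cite{Caniato} for the linear genus bound conjectured there. Song's theorem applies to our $\Sigma_l$ and shows that their singular sets have finite $\mathcal H^{n-7}$-measure. Much less is known on the second question once singularities appear.

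Let us recall the background. Existence of one minimal variety is due to F. Almgren, J. Pitts \cite{Pitts} and R. Schoen--L. Simon \cite{SS}. For $3\leq n+1\leq 7$, K. Irie, F. C. Marques and A. Neves \cite{IMN} deduced generic density of minimal hypersurfaces from the Weyl law \cite{LMN}. Marques, Neves and Song \cite{MNS} improved this to equidistribution on average; see \cite{DH} for recent anisotropic developments. In higher dimensions, Y. Li \cite{Li} showed that a generic metric has infinitely many minimal hypersurfaces. In dimension $8$, Y. Li and Z. Wang \cite{LW} proved generic smoothness and nondegeneracy, which makes low dimensional arguments available there. For $k=1$, Y. Liokumovich and B. Staffa \cite{LS} proved generic density of stationary geodesic nets.

The proofs of density just mentioned rely on B. White's structure theorem \cite{White} or an analogue of it. One finds a minimal object for some nearby metric, makes it nondegenerate, and continues it by the implicit function theorem. No such theory is available for general singular minimal varieties, and even area minimizing hypersurfaces can have fractal singular sets \cite{SimonFractal,Liu}. To our knowledge, generic density was open for hypersurfaces when $n+1\geq 9$, and for $2\leq k\leq n-1$. Theorem \ref{closing} bypasses the structure theorem: since the perturbations form a countable set, Baire's theorem alone gives an open set of good metrics.

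Several ingredients are borrowed. Almost minimizing varifolds, replacements and the combinatorial use of annuli are due to Pitts \cite{Pitts}; see also \cite{CDL}. The deformation away from varifolds of high index follows Marques--Neves \cite{MNindex}. Embedding the parameter spaces in a fixed Euclidean space is a device used by Y. Li \cite{LiIndex}. Using the sublinear growth of widths in place of the Weyl law is an idea of Song \cite{SongDichotomy}, also used in \cite{LS}. The new argument is that of Section \ref{sectionclosing}. It is related in spirit to the continuation of isolated invariant sets \cite{Conley}.

\subsection*{Organization} Section \ref{outline} explains the method. Section \ref{sectioncycles} collects the results that we quote and sets up the widths. Sections \ref{sectionam} and \ref{sectiondef} develop a min-max theory in which the metric varies along the sweepout. Theorems \ref{maina}, \ref{mainb} and \ref{closing} are proved in Section \ref{sectionclosing}. Section \ref{open} lists open problems, and the Appendix contains standard topological and combinatorial facts.

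\section{Outline of proofs}\label{outline}

\subsection{The difficulty}
Take $N=1$. Some min-max width increases along the path $g_t$, so some $g_t$ has a minimal variety meeting $B_1$. With fixed bounds on mass and index, the set of such $t$ is closed. A priori it could be a Cantor set of positive measure, with the width constant on each complementary interval. We have to exclude this.

\subsection{One ball}
Suppose that no rational $t$ works, and let $h(V)$ be a smoothed version of the mass of $V$ in $B_1$. The monotonicity formula gives a constant $a>0$ with the following property. A stationary integral varifold with $h\leq 2a$ misses the support of $\phi_1$, so it does not feel the value of $t$.

Fix a rational $t$ and add to the mass the penalty $\eta\min(a,h)$. Where $h>a$ the penalty is constant, and there is no critical point because $t$ is rational. A critical point with $0<h\leq a$ would be minimal for a metric $O(\eta)$-close to $g$. Compactness excludes this for $\eta\leq \eta_0$, where $\eta_0$ is \emph{independent of $t$}. Hence the penalty does not change the width. But the penalty pays for an increase of $t$ by a fixed amount. So the width is constant in $t$, a contradiction.

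\subsection{Several balls}
We now make $t$ part of the sweepout, subject to $\sum t_j\geq s$, and we increase $s$. To keep the relevant metrics rational, this constraint is replaced by a union of cubes of a fine rational lattice. At a critical point, each $t_j$ is then either a lattice value or irrelevant.

The uniformity of $\eta_0$ needs one more device. We add a tiny term which favors increasing $t_j$ when the mass in $B_j$ is at most $a$. At a critical point of this kind $t_j=1$. The constraint is then inactive, and all the relevant coordinates of $t$ must vanish. So we are again close to the single metric $g$.

\subsection{List of constants}
In Section \ref{sectionclosing} the constants are chosen in this order:
\begin{itemize}
\item $a$ and $\kappa$, which do not depend on the order $p$ of the width;
\item $p$, and then the bounds $m$, $\Lambda$, $L$ on index and mass;
\item the size $\eta_0$ of the penalty, and the step $\delta$;
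\item the mesh $1/K$ of the lattice;
\item the size $\theta$ of the tiny term.
\end{itemize}

\section{Cycles, varifolds and widths}\label{sectioncycles}

\subsection{Notation and quoted results}\label{notation}
Fix $1\leq k\leq n$ and set $q=n+1-k$. Distances, the mass $\Mass$ and the flat norm $\Fl$ refer to a fixed background metric.

Let $\Cyc$ be the group of mod $2$ flat $k$-cycles of finite mass in $M$. These cycles are rectifiable, and the sets $\{\Mass\leq \Lambda\}$ are compact in the flat topology \cite{Fleming}. By the isoperimetric inequality, a cycle of positive dimension and of flat norm less than a small number $\delta$ bounds a chain of mass less than $\delta$.

Let $\Var$ be the space of $k$-varifolds, that is, of finite measures on the bundle of $k$-planes of $M$. We write $\mu_V$ for the weight of $V$, and $|T|$ for the multiplicity one varifold of $T\in \Cyc$. For a signed measure $\nu$ on this bundle, set
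$$\|\nu\|=\sup\Big\{\int f\,d\nu\ ;\ |f|\leq 1,\ \mathrm{Lip}(f)\leq 1\Big\}.$$
This norm induces the weak topology on $\Var$, and closed bounded subsets of $\Var$ are compact.

For a metric $g$, let $J_g$ be the ratio of its $k$-volume element to the background one, and let $\Mass_g(V)=\int J_g\,dV$. When $V$ is viewed as a varifold of $(M,g)$, we mean $J_gV$. With this convention, integrality does not depend on $g$. For a function $u>-1$ we write $g[u]=(1+u)^{2/k}g$, so that
\begin{equation}\label{conformal}
\Mass_{g[u]}(V)=\Mass_g(V)+\int uJ_g\,dV.
\end{equation}

We denote by $\delta_gV(X)$ and $\delta_g^2V(X)$ the first two derivatives of $\Mass_g$ when $V$ is pushed by the flow of a smooth vector field $X$. They are continuous in $(g,V)$. The \emph{index} of a stationary varifold is the supremum of the dimensions of spaces of vector fields on which $\delta^2_gV$ is negative definite.

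When $k=n\geq 2$, we say that $V$ has \emph{optimal regularity} if its support is a smooth embedded hypersurface outside a closed set of dimension at most $n-7$. In this codimension, a stationary integral varifold of finite index is \emph{locally stable}: each point has a neighborhood in which the regular part is stable. Otherwise, since points have zero capacity, there would be infinitely many disjoint unstable annuli around some point.

Besides the monotonicity formula, we use the following local results. Convergence of metrics is always smooth.
\begin{itemize}
\item[(A)] (Allard \cite{Allard,SimonBook}.) A stationary varifold with positive density on its support is rectifiable. If $g_i\to g$, $V_i\to V$, and $V_i$ is integral and stationary for $g_i$, then $V$ is integral and stationary for $g$, and the supports converge locally in the Hausdorff sense.
\item[(SS)] (Schoen--Simon \cite{SS}.) If in addition $k=n\geq 2$, and the $V_i$ have optimal regularity and stable regular parts, then $V$ has optimal regularity.
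\item[(W)] (Wickramasekera \cite[Theorem 18.1]{Wick}; see also \cite{TW}.) Let $V$ be a locally stable stationary integral $n$-varifold, $n\geq 2$. Suppose that its singular set is $\mathcal H^{n-1}$-null, or that no tangent cone is supported on three or more half-hyperplanes with a common boundary. Then $V$ has optimal regularity.
\end{itemize}

Let $\mathcal M_L(g)$ be the set of minimal $k$-varieties of $(M,g)$ with $\Mass(V)\leq L$ and index at most $L$.

\begin{lemme}\label{closed}
Given closed sets $B_1,\dots,B_N\subset M$, the set
$$\mathcal E_L=\{g\ ;\ \text{the support of some }V\in \mathcal M_L(g)\text{ meets every }B_j\}$$
is closed in the space of metrics.
\end{lemme}
\begin{proof}
Let $g_i\to g$, with corresponding varieties $V_i$. We can assume $V_i\to V$. By (A), $V$ is stationary and integral, and its support meets every $B_j$. The bounds on mass and index pass to the limit.

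Suppose that $k=n\geq 2$. Call a point bad if, for each ball around it, the regular part of $V_i$ is unstable in that ball for all large $i$. There are at most $L$ bad points. By (SS), $V$ has optimal regularity away from them, and (W) applies.
\end{proof}

\subsection{Two cut-and-paste lemmas}
Suppose that $T_i,T_i'\in\Cyc$ satisfy $\Fl(T_i'-T_i)\to0$, $|T_i|\to V$ and $|T'_i|\to V'$. After passing to a subsequence, $T'_i-T_i=\partial Q_i$ with $\sum_i\Mass(Q_i)<\infty$. Let $u$ be a Lipschitz function and $E=\{u<r\}$. For almost every $r$, the set $\{u=r\}$ is null for $\mu_V+\mu_{V'}$, and slicing gives
\begin{equation}\label{cut}
T_i+\partial(Q_i\llcorner E)=T_i'\llcorner E+T_i\llcorner (M\setminus E)+Z_i,\qquad \Mass(Z_i)\to 0.
\end{equation}
These cycles are at flat distance $o(1)$ from $T_i$, and their varifolds converge to $V'\llcorner E+V\llcorner(M\setminus E)$.

\begin{lemme}[Gluing]\label{gluing}
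Let $A_1,\dots,A_l$ be open sets with disjoint closures, and let $\Lambda,\rho>0$. There is $\delta>0$ with the following property. Let $T,S_\alpha,R_\alpha\in \Cyc$ have mass at most $\Lambda$, and suppose that for $1\leq \alpha\leq l$,
$$\Fl(S_\alpha-T)+\big\||S_\alpha|-|T|\big\|<\delta,\qquad \spt(R_\alpha-S_\alpha)\subset A_\alpha.$$
Then there is $T'\in\Cyc$ with
$$\Fl\Big(T'-T-\sum_\alpha(R_\alpha-S_\alpha)\Big)<\rho,\qquad
\Big\||T'|-|T|-\sum_\alpha(|R_\alpha|-|S_\alpha|)\Big\|<\rho.$$
\end{lemme}
\begin{proof}
Consider a sequence of counterexamples with $\delta\to0$, whose index we omit. We can assume that $|T|$, and hence each $|S_\alpha|$, converges to some $V$. Write $S_\alpha-T=\partial Q_\alpha$ as above. Choose a small $r$ such that the sets $E_\alpha=\{\dist(\cdot,A_\alpha)<r\}$ are disjoint and the discussion of (\ref{cut}) applies to each of them. Set
$$T'=T+\sum_\alpha\big(\partial(Q_\alpha\llcorner E_\alpha)+R_\alpha-S_\alpha\big).$$
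Up to a chain of mass $o(1)$, this cycle equals $R_\alpha$ in $E_\alpha$ and $T$ elsewhere. Since $(|S_\alpha|-|T|)\llcorner E_\alpha\to0$ weakly, both estimates eventually hold.
\end{proof}

The next lemma takes the place of Pitts' interpolation results.

\begin{lemme}[Mixing]\label{mixing}
Given $l,\Lambda,\rho$, there is $\delta>0$ with the following property. Let $T_0,\dots,T_l\in\Cyc$ have mass at most $\Lambda$ and mutual flat distances less than $\delta$. Let $w_\alpha\geq 0$ with $\sum w_\alpha=1$. Then there is $T'\in \Cyc$ with
$$\Fl(T'-T_0)<\rho,\qquad \Big\||T'|-\sum_\alpha w_\alpha|T_\alpha|\Big\|<\rho.$$
\end{lemme}
\begin{proof}
For $T\in\Cyc$, let $\Var(T)$ be the set of limits of $|T_i|$ along sequences $T_i\to T$ in the flat topology. It is closed and contains $|T|$. By compactness, it is enough to show that $\Var(T)$ is convex. Let $V,V'\in\Var(T)$. We make two observations.

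First, $V'\llcorner E+V\llcorner (M\setminus E)\in \Var(T)$ for every Borel set $E$. For compact $E$, apply (\ref{cut}) with $u=\dist(\cdot,E)$ and let $r\to0$. The general case follows by inner regularity.

Secondly, $V+V''\in \Var(T)$ for every varifold $V''$. It suffices to treat a multiple of the Dirac mass at a plane $\Pi\subset T_xM$. In a chart, take many disjoint tiny $(k+1)$-dimensional boxes near $x$, each with $k$ sides parallel to $\Pi$ and a much shorter last side. The sum $R$ of their boundaries can be given arbitrarily small flat norm, with $|R|$ arbitrarily close to $V''$. Given a cycle $S$, almost every small translate of $R$ satisfies $|S+R|=|S|+|R|$, by Fubini's theorem. This proves the observation.

Now let $w\in[0,1]$. Suppose first that $\mu_V$ and $\mu_{V'}$ have no atoms. Given finitely many continuous test functions $f$, Lyapunov's convexity theorem provides a Borel set $E\subset M$ such that
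$$\int f\,d\big((V'-V)\llcorner E\big)=w\int f\,d(V'-V)$$
for each of them. By the first observation, $wV'+(1-w)V\in\Var(T)$.

In general, use the first observation to replace $V$ and $V'$ by $|T|$ over the countable set of atoms. This deletes their parts over that set. Take the convex combination, and restore the missing part using the second observation.
\end{proof}

\subsection{Sweepouts and widths}
Let $Y$ be a compact polyhedron. The \emph{oscillation} of a map from $Y$ to a metric space is the infimum of the $\delta$ such that each point has a neighborhood whose image has diameter less than $\delta$. No continuity is assumed. If the oscillation is less than $\delta$, then all sufficiently small subsets of $Y$ have images of diameter less than $\delta$.

A map $\Phi:Y\to\Cyc$ whose flat oscillation is less than a constant $\delta_0(M)$ has an \emph{Almgren class} $\lambda(\Phi)\in H^q(Y;\Z_2)$. Its value on a $q$-cycle of $Y$ is the degree mod $2$ with which the corresponding family covers $M$. The construction is recalled in the Appendix. The class is compatible with restriction to subpolyhedra. It is invariant under homotopies of flat oscillation less than $\delta_0$, and so under uniformly small changes of a map of small oscillation.

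We quote one more result.
\begin{itemize}
\item[(GG)] (Gromov \cite{Gromov}, Guth \cite[Theorem 1 and Appendix 3]{Guth}; for $k=n$ see also \cite[Theorem 5.1]{MNinfinite}.) There is $C=C(M)$ such that, for each $p\geq1$, some flat continuous map $\Phi:Y\to\Cyc$ satisfies $\lambda(\Phi)^p\neq0$ and $\sup_Y\Mass(\Phi)\leq Cp^{q/(n+1)}$.
\end{itemize}

Let $P$ be a nonempty compact subset of a Euclidean space. We consider functionals on $P\times\Var$ of the form
\begin{equation}\label{functional}
F(\tau,V)=\Mass_{\gamma_\tau}(V)+f(\tau),
\end{equation}
where the metric $\gamma_\tau$ and the number $f(\tau)$ depend smoothly on $\tau$ in a neighborhood of $P$. We give $P\times \Var$ the distance $|\tau-\tau'|+\|V-V'\|$.

\begin{definition}
A \emph{fine sequence} is a sequence of maps $(\tau_i,\Phi_i):Y_i\to P\times\Cyc$ with uniformly bounded mass, whose oscillations for the distance
$$|\tau-\tau'|+\Fl(T-T')+\big\||T|-|T'|\big\|$$
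tend to zero. We write $x_i(y)=(\tau_i(y),|\Phi_i(y)|)$. The sequence is a \emph{$p$-sweepout} if $\lambda(\Phi_i)^p\neq0$ for large $i$. Its \emph{level} is $\limsup_i\sup_yF(x_i(y))$. The infimum of the levels of $p$-sweepouts is denoted by $W_p(P,F)$.
\end{definition}

By restricting to skeleta, we can always assume that $\dim Y_i\leq pq$. When $P$ is a point and $F=\Mass_g$, we write $\omega_p(g)$ for $W_p(P,F)$. We do not need to compare this number with the usual $p$-width.

\begin{lemme}\label{sublinear}
We have $\omega_p(g)\leq C(g)\,p^{q/(n+1)}$. In particular $\omega_p(g)/p\to0$.
\end{lemme}
\begin{proof}
Take $\Phi$ from (GG) and triangulate $Y$ with mesh tending to zero. If $y$ has barycentric coordinates $w_v(y)$, Lemma \ref{mixing} gives a cycle $\Phi_i(y)$ which is $o(1)$-close to $\Phi(y)$ in flat norm, and whose varifold is $o(1)$-close to $\sum_v w_v(y)|\Phi(v)|$. This sum is continuous in $y$, so $(\Phi_i)$ is a $p$-sweepout with the required level.
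\end{proof}

\section{Almost minimizing varifolds for varying metrics}\label{sectionam}

Let $A\subset M$ and let $g$ be a metric. A \emph{$\delta$-path in $A$} is a finite sequence $T_0,\dots,T_l\in\Cyc$ such that, for all $1\leq s\leq l$,
$$\spt(T_s-T_0)\subset A,\qquad \Fl(T_{s}-T_{s-1})\leq\delta,\qquad \Mass_g(T_s)\leq \Mass_g(T_0)+\delta.$$
Its \emph{gain} is $\Mass_g(T_0)-\Mass_g(T_l)$.

\begin{definition}
A pair $(g,V)$ is \emph{almost minimizing} in an open set $A$ if there are metrics $g_i\to g$, cycles $T_i$ with $|T_i|\to V$, and numbers $\epsilon_i\to0$, $\delta_i>0$, such that for the metric $g_i$, every $\delta_i$-path in $A$ starting at $T_i$ has gain at most $\epsilon_i$.
\end{definition}

This is weaker than Pitts' notion, in which $g_i=g$, so we prove that it still implies regularity. An \emph{annulus} is a set $\{s<\dist(x,\cdot)<r\}$ with $0<s<r$.

\begin{prop}\label{regularity}
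Let $V$ be stationary for $g$, with finite index. Suppose that for each $x\in M$, the pair $(g,V)$ is almost minimizing in all annuli centered at $x$ of sufficiently small outer radius. Then $V$ is a minimal $k$-variety of $(M,g)$.
\end{prop}
\begin{proof}
In this proof, balls, weights and densities are taken with respect to $g$. Fix $x\in\spt \mu_V$. For small $r$, the compact set $K_r=\overline B(x,4r)\setminus B(x,r)$ lies in an annulus $A$ in which $(g,V)$ is almost minimizing. Let $g_i,T_i,\epsilon_i,\delta_i$ be as in the definition.

\textbf{Step 1: replacements.} Consider the endpoints of the $\delta_i$-paths in $K_r$ which start at $T_i$. They form a flat compact set, because a limit of endpoints can be reached by one more step. Let $T_i^*$ be an endpoint of least $g_i$-mass. Then
$$\Mass_{g_i}(T_i)-\epsilon_i\leq \Mass_{g_i}(T_i^*)\leq\Mass_{g_i}(T_i).$$
The cycle $T_i^*$ minimizes $g_i$-mass among cycles which are $\delta_i$-close to it in flat norm and agree with it outside $K_r$. In the interior of $K_r$ it is therefore stationary, stable, and mass minimizing mod $2$ in small balls. If $k=n\geq2$, it is locally a perimeter minimizing boundary there, so it has optimal regularity.

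Let $V_r^*$ be a subsequential limit of $|T_i^*|$. It agrees with $V$ outside $K_r$ and has the same total mass. By (A), it is integral in the interior of $K_r$.

Moreover $V_r^*$ is stationary in $A$, and hence in $M$. Otherwise, the flow of some vector field supported in $A$ would decrease the $g_i$-mass of $T_i^*$ monotonically, by a fixed amount, for all large $i$. Appending a discretization of this flow to the path from $T_i$ to $T_i^*$ would give a gain larger than $\epsilon_i$.

\textbf{Step 2: rectifiability.} The support of $V_r^*$ contains $x$. It must meet $\partial B(x,2r)$, since a small ball carries no nonzero compactly supported stationary varifold. At a point of intersection, $V_r^*$ has density at least $1$. By monotonicity,
$$\mu_V(B(x,5r))=\mu_{V_r^*}(B(x,5r))\geq c(k)r^k.$$
So the density of $V$ has a uniform positive lower bound on its support. By upper semicontinuity of the density, so does that of each tangent varifold of $V$. By (A), all these varifolds are rectifiable.

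\textbf{Step 3: tangent cones.} Let $C$ be a tangent varifold of $V$ at $x$, obtained at scales $r_l\to0$. Along a subsequence, the same rescalings of $V^*_{r_l}$ converge to a stationary varifold $C^*$ in $\R^{n+1}$. It agrees with $C$ outside $\{1\leq|z|\leq4\}$ and has the same mass in that set.

The mass ratio of $C$ at the origin is constant. That of $C^*$ has the same value at radii below $1$ and above $4$, so it is constant by monotonicity. In particular, spheres centered at the origin are null for $C^*$.

In $\{1<|z|<4\}$, a diagonal argument shows that $C^*$ is a limit of rescaled cycles $T_i^*$, for metrics converging to the Euclidean one. Hence it is integral there by (A). If $k=n\geq2$, it has optimal regularity there by (SS).

Thus $C$ and $C^*$ are stationary rectifiable varifolds with constant mass ratio, so they are cones \cite[\S19]{SimonBook}. They agree in the unit ball, so $C=C^*$. It follows that every tangent cone of $V$ is integral. At almost every point the tangent cone is a plane weighted by the density, so $V$ is integral. If $k=n\geq2$, every tangent cone has optimal regularity away from the origin, and (W) applies.
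\end{proof}

\section{The deformation theorem}\label{sectiondef}

Let $P$ and $F$ be as in (\ref{functional}). A \emph{slide} at $\tau\in P$ is a smooth vector field $v$ on the parameter space such that $\tau'+rv(\tau')\in P$ whenever $\tau'\in P$, $r\geq0$, and $|\tau'-\tau|+r$ is small enough.

\begin{definition}
A pair $(\tau,V)\in P\times \Var$ is \emph{$m$-critical} if $V$ is a minimal $k$-variety for $\gamma_\tau$ of index at most $m$, and $\partial_\tau F(\tau,V)\cdot v(\tau)\geq0$ for every slide $v$ at $\tau$.
\end{definition}

\begin{theo}\label{deformation}
Let $\mathcal K\subset P\times \Var$ be a compact set containing no $m$-critical pair, and let $\rho>0$. There is $\epsilon>0$ with the following property. For each fine sequence $(\tau_i,\Phi_i)$ with $\dim Y_i\leq m$, there is a fine sequence $(\tau_i',\Phi_i')$ on the same polyhedra such that $\lambda(\Phi_i')=\lambda(\Phi_i)$ for large $i$ and, uniformly in $y$,
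\begin{enumerate}[label=(\roman*)]
\item $\dist(x_i'(y),x_i(y))\leq\rho+o(1)$,
\item $F(x_i'(y))\leq F(x_i(y))+o(1)$,
\item $F(x_i'(y))\leq F(x_i(y))-\epsilon+o(1)$ whenever $x_i(y)\in\mathcal K$.
\end{enumerate}
\end{theo}

\begin{proof}
Set $D=3^{2m+1}$, and let $\rho'>0$ be a small number fixed at the end. A \emph{tower} is a finite sequence of concentric annuli in which each outer radius is at most a quarter of the preceding inner radius.

\textbf{Step 1: a covering of $\mathcal K$.} We claim that each $(\tau,V)\in\mathcal K$ is the center of an open ball $\mathcal B\subset P\times \Var$ of one of the following types. The conditions are required for all $(\tau',V')\in3\mathcal B$, and they refer to the metric $\gamma_{\tau'}$.
\begin{enumerate}[label=(\alph*)]
\item A fixed vector field $X$ satisfies $\delta V'(X)\leq-1$.
\item On a fixed $(m+1)$-dimensional space $E$ of vector fields, with a fixed Euclidean norm, $\delta^2V'(X)\leq-|X|^2$.
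\item For a fixed $v$ and a fixed $r_0>0$, we have $\tau'+rv(\tau')\in P$ for $0\leq r\leq r_0$, and $\partial_\tau F\cdot v(\tau')\leq-1$ throughout $3\mathcal B$.
\item There are a fixed tower of $4^D$ annuli and a fixed $\epsilon_{\mathcal B}>0$ with the following property. If $V'=|T|$ and $A$ belongs to the tower, then $\mu_{V'}(A)<\rho'$, and for every $\delta>0$ some $\delta$-path in $A$ starting at $T$ has gain larger than $\epsilon_{\mathcal B}$.
\end{enumerate}
If $V$ is not stationary we obtain (a). If it is stationary with index larger than $m$ we obtain (b). If it is a minimal variety of index at most $m$, then some slide decreases $F$, and a multiple of that slide gives (c).

In the remaining case, Proposition \ref{regularity} gives a point of $M$ which is the center of arbitrarily small annuli where $(\gamma_\tau,V)$ is not almost minimizing. Since $V$ is stationary, $\mu_V$ has no atoms. We can therefore choose a tower of such annuli inside a closed ball of weight less than $\rho'$. Negating the definition of almost minimizing gives (d).

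Cover $\mathcal K$ by finitely many of these balls $\mathcal B_l$.

\textbf{Step 2: smooth moves.} Let $\zeta_l:P\times\Var\to[0,1]$ be Lipschitz, equal to $1$ on $\mathcal B_l$ and to $0$ outside $2\mathcal B_l$. Let $r\in(0,1)$ be small. We treat the balls of types (a), (b), (c) one after another. For the ball $\mathcal B_l$, we move the current pair over $y$ during the time $r\zeta_l(x_i(y))$, where $x_i(y)$ is the original pair.

In case (a) we push the cycle by the flow of $X$. In case (c) we move the current parameter $\tau'$ with constant velocity $v(\tau')$.

In case (b), let $G_i(y)\in E$ represent the restriction to $E$ of the first variation of the current cycle. The oscillation of $G_i$ is $o(1)$, so $G_i$ is $o(1)$-close to a piecewise linear map $\tilde G_i$. Since $\dim Y_i<\dim E$, general position lets us assume that $\tilde G_i$ has no zero. We push the cycle by the flow of $-\tilde G_i(y)/|\tilde G_i(y)|$. The initial derivative of the mass is then at most $o(1)$.

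Only cycles whose mass is bounded in terms of the covering are moved. So we can choose $r$, independently of the fine sequence, such that the total displacement is less than $\rho/2$ and less than the radius of every $\mathcal B_l$. The $l$-th move then takes place in $3\mathcal B_l$. In each of the three cases, it lowers $F$ by at least
$$\tfrac12r^2\zeta_l(x_i(y))^2-o(1).$$
The vector fields used stay in a bounded subset of a finite dimensional space. Push-forward by their flows is uniformly continuous in the field and the cycle, on sets of bounded mass. Hence each move preserves fineness. Each move is also a homotopy of flat oscillation $o(1)$, so it preserves $\lambda$.

Call the resulting sequence $(\tau_i',\Psi_i)$. It satisfies (ii). It satisfies (iii) with $\epsilon=r^2/2$, except possibly on the set $Z_i$ of points $y$ for which $x_i(y)$ lies in a ball $\mathcal B_l$ of type (d). At such a point, the new pair lies in $3\mathcal B_l$.

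\textbf{Step 3: moves in annuli.} Embed $Y_i$ in $\R^{2m+1}$. Tile this space by closed lattice cubes $C_\alpha$, and let $O_\alpha$ be the concentric open cubes of twice the side. Each $O_\alpha$ meets fewer than $D$ others. Take the cubes so small that the image of $O_\alpha\cap Y_i$ under $(\tau'_i,\Psi_i)$ has diameter at most $\delta_i$, where $0<\delta_i\to0$.

Keep only the $\alpha$ for which $C_\alpha$ contains a point $y_\alpha\in Z_i$. Each of them has a tower given by (d). By Lemma \ref{selection}, we can choose an annulus $A_\alpha$ in this tower so that $\overline{A_\alpha}\cap \overline{A_\beta}=\varnothing$ whenever $\alpha\neq\beta$ and $O_\alpha\cap O_\beta\neq\varnothing$. Choose a $\delta_i$-path
$$T^\alpha_0=\Psi_i(y_\alpha),\ T^\alpha_1,\ \dots,\ T^\alpha_{l_\alpha}$$
in $A_\alpha$, for the metric $\gamma_{\tau_i'(y_\alpha)}$, whose gain exceeds the least number $\epsilon_1$ among the $\epsilon_{\mathcal B_l}$. Let $V_\alpha:[0,l_\alpha]\to\Var$ be the piecewise affine map with $V_\alpha(s)=|T^\alpha_s|$ at the integers. Let $s_\alpha:\R^{2m+1}\to[0,l_\alpha]$ be continuous, compactly supported in $O_\alpha$, and equal to $l_\alpha$ on $C_\alpha$.

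Fix $y\in Y_i$. At most $D$ of the numbers $s_\alpha(y)$ are nonzero, and the corresponding annuli have disjoint closures. Round each of these numbers up or down to an integer $\bar s_\alpha$. For each of the at most $2^D$ ways of doing so, apply Lemma \ref{gluing} with
$$T=\Psi_i(y),\qquad S_\alpha=T_0^\alpha,\qquad R_\alpha=T^\alpha_{\bar s_\alpha}.$$
The resulting cycles have mutual flat distances $o(1)$. Apply Lemma \ref{mixing} to them, with the product weights of multilinear interpolation. We obtain a cycle $\Phi_i'(y)$ such that
\begin{align}
\Phi'_i(y)&=\Psi_i(y)+\sum_\alpha\big(T^\alpha_{\lfloor s_\alpha(y)\rfloor}-T_0^\alpha\big)+o(1)&&\text{for the norm }\Fl,\label{newflat}\\
|\Phi'_i(y)|&=|\Psi_i(y)|+\sum_\alpha\big(V_\alpha(s_\alpha(y))-V_\alpha(0)\big)+o(1)&&\text{for the norm }\|\cdot\|.\label{newvar}
\end{align}
The errors are uniform in $y$, because the masses are bounded and only finitely many annuli occur.

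These formulas show that $(\tau_i',\Phi_i')$ is fine. Replacing $s_\alpha$ by $us_\alpha$, $0\leq u\leq1$, in the sum in (\ref{newflat}) gives a homotopy of flat oscillation $o(1)$. So $\lambda$ is unchanged.

Now evaluate $\Mass_{\gamma_{\tau_i'(y)}}$ on (\ref{newvar}). Each term of the sum contributes at most $o(1)$. If $y\in Z_i$, then $y$ lies in one of the cubes $C_\alpha$ that we kept, and that term contributes at most $-\epsilon_1+o(1)$. This proves (ii) and (iii) with $\epsilon=\min(r^2/2,\epsilon_1)$.

Finally, each term of the sum is a signed measure carried by $A_\alpha$. By (d) and the definition of a path, its total variation is at most $C\rho'+o(1)$, where $C$ depends only on the family $(\gamma_\tau)_{\tau\in P}$. Taking $\rho'=\rho/(2CD)$ gives (i).
\end{proof}

\section{The closing lemma and generic density}\label{sectionclosing}

\subsection{Setting}
We prove Theorem \ref{closing} by contradiction. With $\mathcal E_L$ as in Lemma \ref{closed}, we assume that
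\begin{equation}\label{assumption}
g_t\notin \mathcal E_L\qquad\text{for all }L\text{ and all rational }t\in[0,1]^N.
\end{equation}
This includes $t=0$, for which $g_t=g$.

Choose smooth functions $\psi_j:M\to[0,1]$ supported in $B_j$ and equal to $1$ near $\spt\phi_j$. Set
$$\xi_j(V)=\int\phi_jJ_g\,dV,\qquad h_j(V)=\int\psi_jJ_g\,dV.$$
Then $0\leq\xi_j\leq h_j$ and $\sum_jh_j\leq\Mass_g$. The metrics
$$g_{t,u}=g\Big[\sum_jt_j\phi_j+\sum_ju_j\psi_j\Big],\qquad t\in[0,1]^N,\quad u\in[0,2]^N,$$
form a compact family. By the monotonicity formula, there is $a>0$ such that every integral varifold $V$ which is stationary for one of them satisfies
\begin{equation}\label{dichotomy}
h_j(V)\leq2a\quad\Longrightarrow\quad\spt\mu_V\cap\spt\phi_j=\varnothing.
\end{equation}

Let $S$ be the simplex of all $\sigma=(\sigma_0,\dots,\sigma_N)$ with $\sigma_j\geq0$ and $\sum_{j=0}^N\sigma_j=1$. Define the penalty
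$$\chi(\sigma,V)=\sigma_0a+\sum_{j=1}^N\sigma_jh_j(V).$$
For $\eta,\theta\in[0,1]$, define
$$F_{\eta,\theta}(t,\sigma,V)=\Mass_g(V)+\sum_{j=1}^Nt_j\xi_j(V)+\theta\sum_{j=1}^Nt_j\big(h_j(V)-2a\big)+\eta\,\chi(\sigma,V).$$
By (\ref{conformal}), this is a functional of the form (\ref{functional}). Its parameter is $\tau=(t,\sigma)$, and its metric is
\begin{equation}\label{metric}
\gamma_\tau=g_{t,u},\qquad u_j=\theta t_j+\eta\sigma_j.
\end{equation}

Fix $p>N$ and set $m=pq$. For $s\leq1$, let
$$\Delta_s=\Big\{t\in[0,1]^N\ ;\ \sum_jt_j\geq s\Big\},\qquad w_p(s)=W_p(\Delta_s\times S,F_{0,0}).$$
The function $w_p$ is nondecreasing. Taking $t=0$ shows that $w_p(0)\leq\omega_p(g)$. We will prove that $w_p(1/2)\leq w_p(0)$, and that this cannot hold for all $p$.

\subsection{Choice of the constants}
All the parameter sets below contain the points with $t=(1,\dots,1)$, and
$$\Mass_g-2Na\leq F_{\eta,\theta}\leq3\Mass_g+a.$$
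Set $\Lambda=3\omega_p(g)+(2N+1)a+2$. For any of our problems, a $p$-sweepout whose level is within $1$ of the infimum satisfies $\Mass_g\leq\Lambda$ for large $i$. It follows that the min-max values are continuous in $(\eta,\theta)$. Note also that $0\leq \chi\leq\Lambda$ where $\Mass_g\leq \Lambda$.

Choose $L\geq m$ such that $\Mass_g\leq\Lambda$ implies $\Mass\leq L$. Since $\mathcal E_L$ is closed and does not contain $g$, there is $\eta_0\in(0,1/2)$ such that
\begin{equation}\label{gap1}
g_{0,u}\notin\mathcal E_L\qquad\text{for all }u\in[0,2\eta_0]^N.
\end{equation}
Set $\delta=\eta_0a/\Lambda\leq\eta_0$, and fix an integer $K\geq2N/\delta$. By (\ref{assumption}) and Lemma \ref{closed}, there is $\theta_0\in(0,\eta_0)$ such that
\begin{equation}\label{gap2}
g_{t,u}\notin\mathcal E_L\qquad\text{for all }t\in[0,1]^N\cap K^{-1}\Z^N\text{ and }u\in[0,\theta_0]^N.
\end{equation}
For $s\leq1/2$, define the \emph{staircase}
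$$\Omega_s=\Big\{t\in[0,1]^N\ ;\ \sum_j\lfloor Kt_j\rfloor\geq Ks\Big\}.$$
It is compact, and our choice of $K$ gives
\begin{equation}\label{inclusions}
\Delta_{s+\delta/2}\subset\Omega_s\subset\Delta_s.
\end{equation}

\subsection{The penalty vanishes at critical pairs}

\begin{lemme}\label{key}
Let $s\leq1/2$, $0<\eta\leq\eta_0$ and $0<\theta\leq\theta_0$. Let $((t,\sigma),V)$ be $m$-critical for $(\Omega_s\times S,F_{\eta,\theta})$, with $\Mass_g(V)\leq\Lambda$. Then $\chi(\sigma,V)=0$.
\end{lemme}
\begin{proof}
Moving $\sigma$ towards any point of $S$ is a slide, and $F_{\eta,\theta}$ is affine in $\sigma$. Since $\eta>0$, the point $\sigma$ minimizes $\chi(\cdot,V)$. Thus
$$\chi(\sigma,V)=\min\big(a,h_1(V),\dots,h_N(V)\big).$$
Suppose that this number is positive. Then the support of $V$ meets every $B_j$.

Let $I=\{j\ ;\ h_j(V)>2a\}$. Set $\hat t_j=t_j$ for $j\in I$, and $\hat t_j=0$ otherwise. Let $u$ be as in (\ref{metric}). By (\ref{dichotomy}), the metrics $g_{t,u}$ and $g_{\hat t,u}$ agree near the support of $V$. Hence $V\in\mathcal M_L(g_{\hat t,u})$, and
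\begin{equation}\label{inE}
g_{\hat t,u}\in\mathcal E_L.
\end{equation}
We have $\partial_{t_j}F_{\eta,\theta}=\xi_j(V)+\theta(h_j(V)-2a)$. Using (\ref{dichotomy}) again,
\begin{equation}\label{signs}
\partial_{t_j}F_{\eta,\theta}>0\ \text{ if }j\in I,\qquad\partial_{t_j}F_{\eta,\theta}<0\ \text{ if }h_j(V)\leq a.
\end{equation}

\textbf{Case A: $h_j(V)>a$ for every $j$.} Then $\sigma_1=\dots=\sigma_N=0$, so $u\in[0,\theta_0]^N$. If $Kt_j$ is not an integer, then decreasing $t_j$ is a slide, because $\lfloor Kt_j\rfloor$ is locally constant. By (\ref{signs}), $Kt_j$ is therefore an integer for every $j\in I$. So $\hat t\in K^{-1}\Z^N$, and (\ref{inE}) contradicts (\ref{gap2}).

\textbf{Case B: $h_l(V)\leq a$ for some $l$.} If $t_l<1$, then increasing $t_l$ is a slide. So $t_l=1$ by (\ref{signs}). Every $t'\in[0,1]^N$ near $t$ then has $\lfloor Kt_l'\rfloor\geq K-1\geq Ks$, and thus lies in $\Omega_s$. Hence decreasing any positive coordinate of $t$ is a slide. By (\ref{signs}), $t_j=0$ for every $j\in I$. So $\hat t=0$. Since $u\in[0,2\eta_0]^N$, (\ref{inE}) contradicts (\ref{gap1}).
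\end{proof}

\subsection{The continuation argument}

\begin{lemme}\label{free}
For $s\leq1/2$, we have $W_p(\Omega_s\times S,F_{\eta_0,0})\leq W_p(\Omega_s\times S,F_{0,0})$.
\end{lemme}
\begin{proof}
Fix $\theta\in(0,\theta_0]$ and write $W(\eta)=W_p(\Omega_s\times S,F_{\eta,\theta})$. Let $0<\eta<\eta_0$ and $b>0$. By Lemma \ref{key}, the compact set
$$\mathcal K=\{\Mass_g\leq\Lambda,\ \chi\geq b\}\subset\Omega_s\times S\times\Var$$
contains no $m$-critical pair for $F_{\eta,\theta}$. Choose $\rho>0$ so that $\chi$ changes by less than $b$ within distance $2\rho$ of any pair with $\Mass_g\leq\Lambda$. Let $\epsilon$ be given by Theorem \ref{deformation}.

Take a $p$-sweepout with $\dim Y_i\leq m$ and of level $\ell<W(\eta)+1$, and deform it by that theorem. The new $p$-sweepout has level at most $\ell$. For large $i$, a new pair with $\chi\geq2b$ comes from an old pair in $\mathcal K$. At such a pair, $F_{\eta,\theta}\leq\ell-\epsilon+o(1)$. Since $F_{\eta+r,\theta}=F_{\eta,\theta}+r\chi$, we get for small $r>0$
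$$W(\eta+r)\leq\ell+\max(2br,\ \Lambda r-\epsilon).$$
Let $\ell\to W(\eta)$. We find $W(\eta+r)\leq W(\eta)+2br$ for all small $r>0$.

As $b$ is arbitrary, the upper right Dini derivative of $W$ is nonpositive at every point of $(0,\eta_0)$. Since $W$ is continuous, $W(\eta_0)\leq W(0)$. We conclude by letting $\theta\to0$.
\end{proof}

\begin{lemme}\label{pays}
For $s\leq1/2$, we have $w_p(s+\delta)\leq W_p(\Omega_s\times S,F_{\eta_0,0})$.
\end{lemme}
\begin{proof}
For $(t,\sigma)\in\Omega_s\times S$, set
$$t_j'=\min\big(1,\ t_j+\delta(\sigma_j+\sigma_0)\big).$$
This is a Lipschitz function of $(t,\sigma)$. Either some $t'_j$ equals $1$, or $\sum t_j'\geq\sum t_j+\delta$. In both cases $t'\in\Delta_{s+\delta}$. If $\Mass_g(V)\leq\Lambda$, then
$$\sum_j(t_j'-t_j)\xi_j(V)\leq\delta\sum_{j=1}^N\sigma_jh_j(V)+\delta\sigma_0\Lambda\leq\eta_0\,\chi(\sigma,V).$$
Thus $F_{0,0}(t',\sigma,V)\leq F_{\eta_0,0}(t,\sigma,V)$. It remains to apply this change of parameter to nearly optimal sweepouts.
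\end{proof}

By Lemmas \ref{free} and \ref{pays} and by (\ref{inclusions}), we have $w_p(s+\delta)\leq w_p(s+\delta/2)$ for all $s\leq1/2$. The step $\delta$ does not depend on $s$. Iterating from $s=-\delta/2$, we obtain
\begin{equation}\label{upper}
w_p(1/2)\leq w_p(0)\leq\omega_p(g)\qquad\text{for every }p>N.
\end{equation}

\subsection{End of proof of Theorem \ref{closing}}
Apply Lemma \ref{vanishing} to a ball on which $\phi_j$ is bounded away from zero, for each $j$. We get $\kappa>0$, independent of $p$, with the following property. If a map $\Phi$ has flat oscillation less than $\kappa$, and if for some $j$ it satisfies $\xi_j(|\Phi|)\leq2\kappa$ everywhere, then $\lambda(\Phi)=0$.

Consider a $p$-sweepout with parameters in $\Delta_{1/2}\times S$. For large $i$, triangulate $Y_i$ so that each function $\xi_j(|\Phi_i|)$ varies by less than $\kappa$ on each closed simplex. Let $Y_i^j$ be the union of the closed simplices on which $\xi_j\leq2\kappa$. Let $Y_i'$ be the union of those on which $\xi_j\geq\kappa$ for every $j$. These $N+1$ subcomplexes cover $Y_i$.

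The class $\lambda=\lambda(\Phi_i)$ vanishes on each $Y_i^j$. If $\lambda^{p-N}$ vanished on $Y_i'$, the relative cup product would give $\lambda^p=0$. Hence the restrictions of $\Phi_i$ to $Y_i'$ form a $(p-N)$-sweepout. On $Y_i'$ we have
$$F_{0,0}=\Mass_g+\sum_jt_j\xi_j\geq\Mass_g+\kappa/2.$$
Therefore $w_p(1/2)\geq\omega_{p-N}(g)+\kappa/2$. Together with (\ref{upper}), this gives
$$\omega_p(g)\geq\omega_{p-N}(g)+\kappa/2\qquad\text{for every }p>N.$$
So $\omega_p(g)$ grows at least linearly, which contradicts Lemma \ref{sublinear}. Assumption (\ref{assumption}) is false, and Theorem \ref{closing} is proved. \qed

\subsection{Proof of Theorems \ref{maina} and \ref{mainb}}
Fix disjoint closed balls $B_1,\dots,B_N$. Let $\mathcal O$ be the union over $L$ of the interiors in $\mathcal G$ of the sets $\mathcal E_L\cap\mathcal G$. We claim that the open set $\mathcal O$ is dense.

Let $\mathcal U\subset\mathcal G$ be open and nonempty. Choose a nonempty open set $\mathcal U'\subset\mathcal U$, and functions $\phi_j$ as in Theorem \ref{closing}, small enough that $g_t\in\mathcal U$ for all $g\in\mathcal U'$ and $t\in[0,1]^N$. By that theorem, $\mathcal U'$ is covered by the countably many sets
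$$\{g\in\mathcal U'\ ;\ g_t\in\mathcal E_L\},\qquad t\in[0,1]^N\cap\mathbb Q^N,\quad L\in\mathbb N.$$
They are closed in $\mathcal U'$ by Lemma \ref{closed}. By Baire's theorem, one of them has an interior point. For fixed $t$, the map $g\mapsto g_t$ is a homeomorphism of $\mathcal G$. So $\mathcal O$ meets $\mathcal U$, as claimed.

For each $l\geq1$, choose the balls so that any set which meets all of them is $1/l$-dense in $M$. Let $\mathcal O_l$ be the corresponding open dense set. Every $g\in\bigcap_l\mathcal O_l$ has minimal $k$-varieties $V_l$ whose supports converge to $M$.

By monotonicity, each of these supports has finitely many components and finite $\mathcal H^k$-measure. Each component carries a stationary integral varifold and is nowhere dense. So infinitely many distinct components occur, and Theorem \ref{mainb} follows.

If $k=n\geq2$, let $\Sigma_l$ be the support of $V_l$, with multiplicity one. Its regular part is minimal and its singular set has dimension at most $n-7$, so it is stationary by the usual cutoff argument. The multiplicity of $V_l$ is locally constant on the regular part. Hence the index of $\Sigma_l$ is at most that of $V_l$. This proves Theorem \ref{maina}. \qed

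\section{Open problems}\label{open}

\subsection{Equidistribution}
Our argument depends on (\ref{dichotomy}), which concerns varieties that miss an open set. It gives no control on the proportion of the area which lies in that set. We expect the following extension of \cite{MNS}.

\medskip
$\mathbf C_1$: In every dimension, a generic metric has a sequence of closed embedded minimal hypersurfaces which equidistributes on average.

\subsection{Connectedness and widths}
The varieties in Theorem \ref{closing} are found by contradiction, and we do not identify their masses.

\medskip
$\mathbf Q_1$: For $n+1\geq8$ and without curvature assumptions, can the $\Sigma_l$ in Theorem \ref{maina} be chosen connected?

\medskip
$\mathbf Q_2$: In all dimensions and codimensions, do the varieties which realize the widths of a generic metric already have dense union?

\section{Appendix}

\subsection{The Almgren class}
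We recall the construction from \cite{Almgren,Guth}. Let $\Phi:Y\to\Cyc$ have flat oscillation less than a small number $\delta$. Triangulate $Y$ so that the image of each simplex has flat diameter less than $\delta$. Set $c(v)=\Phi(v)$ at the vertices. For $1\leq l\leq q$, the isoperimetric inequality lets us assign inductively to each $l$-simplex $e$ a $(k+l)$-chain $c(e)$ with
$$\partial c(e)=c(\partial e),\qquad\Mass(c(e))\leq C(n)\delta.$$

If $z$ is a simplicial $q$-cycle, then $c(z)$ is an $(n+1)$-cycle mod $2$, so it is $0$ or $[M]$. It is $0$ when $z$ is the boundary of a simplex, because its mass is then small. We obtain a homomorphism $H_q(Y;\Z_2)\to\Z_2$, and this is the class $\lambda(\Phi)$. Performing the same construction on $Y\times[0,1]$, starting from given choices at the two ends, shows that the class is independent of the choices and invariant under homotopies of small oscillation.

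The next lemma is the local form of Almgren's lower bound for sweepouts.

\begin{lemme}\label{vanishing}
For each open ball $U\subset M$ there is $\kappa_U>0$ with the following property. If $\Phi:Y\to\Cyc$ has flat oscillation less than $\kappa_U$, and every $\Phi(y)$ has mass at most $\kappa_U$ in $U$, then $\lambda(\Phi)=0$.
\end{lemme}
\begin{proof}
Let $\pi:M\to S^{n+1}$ be a smooth map of degree one mod $2$ which is constant outside a compact subset of $U$. All the chains $\pi_\#c(e)$, including those of the vertices, have mass at most $C\kappa_U$.

For $\dim e<q$, the isoperimetric inequality in $S^{n+1}$ gives inductively chains $b(e)$ of mass at most $C\kappa_U$ with
$$\partial b(e)=\pi_\#c(e)+b(\partial e).$$
For $\dim e=q$, the right-hand side is an $(n+1)$-cycle of small mass, so it vanishes. Summing over the simplices of a $q$-cycle $z$ gives $\pi_\#c(z)=0$. Hence $c(z)=0$.
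\end{proof}

\subsection{Choosing disjoint annuli}
The following is a version of Pitts' combinatorial lemma \cite[4.9]{Pitts}. Towers were defined in the proof of Theorem \ref{deformation}.

\begin{lemme}\label{selection}
Suppose that a tower of $4^D$ annuli is attached to each vertex of a finite graph of degree at most $D$. Then one annulus can be chosen in each tower so that adjacent vertices receive annuli with disjoint closures.
\end{lemme}
\begin{proof}
Consider two towers, with $4l$ and $4l'$ annuli. Let $r$ be the largest outer radius among the $l$ innermost annuli of the first tower. Define $r'$ in the same way from the $l'$ innermost annuli of the second. By symmetry, assume that $r\leq r'$.

The closures of the other $3l'$ annuli of the second tower are at mutual distance at least $3r'$. The closures of the $l$ innermost annuli of the first tower lie in a set of diameter at most $2r$. This set meets at most one of those $3l'$ closures. So there are subtowers, with $l$ and $l'$ annuli, whose unions have disjoint closures.

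Apply this to the edges of the graph one at a time. The size of each tower is divided by $4$ at most $D$ times, so at least one annulus remains in each.
\end{proof}

\end{document}
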